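\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Guionnet-Jones-Shlyakhtenko subfactors and Bogoliubov actions]{Guionnet-Jones-Shlyakhtenko subfactors and free Bogoliubov actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the operator-valued semicircular algebras of spherical bimodules over a $II_1$ factor, and use this to identify the Guionnet-Jones-Shlyakhtenko subfactor of any subfactor planar algebra as an inclusion. For a finite-dimensional Kac algebra, all faithful free Bogoliubov actions on two or more generators are conjugate, and the subfactor is their fixed point subfactor.
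\end{abstract}

\maketitle

The construction of Guionnet, Jones and Shlyakhtenko \cite{GJS1} (GJS for short) turns a subfactor planar algebra $P$ of modulus $\delta>1$ into a tower $M_0\subseteq M_1\subseteq\cdots$ of $II_1$ factors. For the planar algebra $P(H)$ of a Kac algebra $H$ of dimension $n>1$, Kodiyalam and Sunder \cite{KS} proved that $M_0\cong LF(2n\sqrt n-2n+1)$ and $M_1\cong LF(2\sqrt n-1)$. Later it was shown that $M_k\cong LF(1+2\delta^{-2k}(\delta-1)I)$ for every $P$ of finite depth and global index $I$ (\cite{GJS2}, see also \cite{KS3}), and that $M_k\cong LF(\infty)$ in infinite depth \cite{Hrt}. By OpenAI's recent theorem \cite{OAI}, all these factors are isomorphic.

These results identify the factors one at a time. Here we identify the \emph{inclusion}. For $P(H)$ we prove that
$$
(M_0\subseteq M_1)\ \cong\ \big(LF(d)^H\subseteq LF(d)\big)
$$
for every faithful free Bogoliubov action of $H$ on $LF(d)$, $2\le d\le\infty$, and that all these actions are conjugate (Theorem \ref{main}). For arbitrary $P$, the GJS tower is isomorphic to the semicircular tower built on any generator, of dimension greater than $1$, of the tensor category of $P$. It is also isomorphic to all its amplifications, and its shift is the GJS tower of the dual planar algebra (Theorem \ref{tower}). Behind this is a classification: for a spherical bimodule $X$ of dimension greater than $1$, the inclusion $B\subseteq\Gamma(B,X)$ remembers exactly the tensor category that $X$ generates (Theorem \ref{class}).

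The idea of absorbing a free generator by flows that barely move the other generators is from \cite{OAI}. We use it in the form given by Shlyakhtenko \cite{Shl3}, where the new generator is rotated onto a conjugate variable. Both papers obtain their flows from group cocycles and words in free Haar unitaries. A general bimodule, an irreducible one for instance, offers no such free decomposition over $B$. Our flows come instead from gradients of long random tensors. They are accurate only on a small corner of the new generator, which is therefore absorbed one corner at a time. The quantity to be estimated is the free Stein kernel familiar from \cite{KNPS}. No theorem of \cite{OAI} or \cite{Shl3} is assumed.

In \S1 we realise the GJS tower inside a semicircular algebra, and \S2 supplies the flows and an isomorphism criterion. The estimates are in \S3. We determine $\Gamma(B,X)$ in \S4 and the tower in \S5. Kac algebras, and what remains open, are the subject of \S6.

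\section{Semicircular algebras and the GJS tower}

Von Neumann algebras have separable predual and carry a faithful normal finite trace $\tau$, which isomorphisms preserve up to normalisation. We write $N\cong_BN'$ if some isomorphism is the identity on the common subalgebra $B$. For a $B$-$B$-bimodule $X$, let $X^k$ be its $k$-th tensor power over $B$, let $\F(X)=\oplus_{k\ge0}X^k$, and let $dX$ be the sum of $d\le\infty$ copies of $X$. For $N\supseteq B$ put $[X]_N=L^2(N)\otimes_BX\otimes_BL^2(N)$.

A \emph{real} bimodule is a separable bimodule with an antiunitary involution $J$ such that $J(a\xi b)=b^*(J\xi)a^*$. For any $X$, the flip makes $X^\sharp=X\oplus\overline X$ real, and $X^\sharp\cong2X$ if $X$ was real already. For real $X$, the semicircular algebra $\Gamma(B,X)$ is generated on $\F(X)$ by $B$ and the operators $s(\xi)=\ell(\xi)+\ell(J\xi)^*$, where $\xi$ is a bounded vector and $\ell(\xi)$ is its creation operator. The vacuum gives a faithful trace, and $L^2(\Gamma(B,X))=\F(X)$. We use the following standard facts; see \cite{Shl1}.
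\begin{itemize}
\item[(S1)] $\Gamma(B,X\oplus Y)=\Gamma(B,X)*_B\Gamma(B,Y)$, and $N*_B\Gamma(B,X)=\Gamma(N,[X]_N)$ for $N\supseteq B$.
\item[(S2)] $\Gamma(Q\otimes B,L^2(Q)\otimes X)=Q\otimes\Gamma(B,X)$, and $\Gamma(\C,\C^d)=LF(d)$, where $LF(1)=L\mathbb Z$.
\item[(S3)] $p\Gamma(B,X)p=\Gamma(pBp,pXp)$ if $B$ is a factor and $p\in B$ is a projection.
\end{itemize}

Call a bimodule over a $II_1$ factor \emph{spherical} if it is a countable direct sum of irreducible bimodules, each with finite and equal left and right dimensions. We treat two settings together.
\begin{itemize}
\item[(I)] $B$ is a $II_1$ factor and $X$ is real and spherical, of finite dimension $\delta>1$.
\item[(II)] $B_{-1}\subseteq B_0$ is an extremal subfactor of finite index $\delta^2>1$, with a tunnel $B_0\supseteq B_{-1}\supseteq B_{-2}\supseteq\cdots$. We take $B=B_0\oplus B_{-1}$, with central projections $z_0,z_1$ weighted so that $\tau(z_0)=\delta\tau(z_1)$, and $X=({}_{B_0}L^2(B_0)_{B_{-1}})^\sharp$.
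\end{itemize}
In both, $J$ provides cups and caps, and intertwiners between tensor powers of $X$ obey the usual spherical diagram calculus with loop value $\delta$. For a minimal central projection $z$ of $B$, the spaces $P^z_n$ of $B$-central vectors in $zX^{2n}z$ form a subfactor planar algebra $P^z$. In (II), $P^{z_1}$ is the dual of $P^{z_0}$, and every subfactor planar algebra of modulus $\delta$ occurs as $P^{z_0}$ \cite{Ppa,Jns}.

Put $\|\kappa\|_2=Tr(\kappa^*\kappa)^{1/2}$ for an intertwiner $\kappa$, where $Tr$ closes all strands. Bending strands does not change $\|\kappa\|_2$. Also $\|\kappa\|\le\|\kappa\|_2$, because nonzero projections have $Tr\ge1$.

Let $N=\Gamma(B,X)$, and let $N^\circ$ be the algebra of \emph{polynomials}, generated by $B$ and the $s(\xi)$. It is the tensor algebra over $B$ of the bounded vectors of $X$. As a subspace of $\F(X)$ it consists of the bounded vectors of finite degree. We identify these vectors with the corresponding operators. The product is then given by \emph{Wick's formula}: $uv$ is the sum over $j\ge0$ of the diagrams that join the last $j$ strands of $u$ to the first $j$ strands of $v$.

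Let $U$ and $V$ each be $X$ or $L^2(Bz)$. An intertwiner $\kappa:U\to X^i\otimes V\otimes X^j$ extends to an $N$-$N$-bimodule map $\hat\kappa:[U]_N\to[V]_N$. By Wick's formula, $\hat\kappa$ is a sum of $(i+1)(j+1)$ operators, each obtained by bending strands of $\kappa$ and tensoring with identities. Hence, as in the Haagerup inequality of \cite{Bzj},
\begin{equation}\label{haag}
\|\hat\kappa\|\le(i+1)(j+1)\|\kappa\|_2 .
\end{equation}
In the same way, $u\in P^z_n$ has norm at most $(2n+1)\|u\|_2$ in $N$. Finite sums of maps $\hat\kappa$ will be called \emph{polynomial maps}. They are closed under composition and under adjoints, the latter being given by mirror images.

We use the GJS tower in the orthogonal form of \cite{JSW,KS2}. There $M_k$ is the completion of $\oplus_{n\ge0}P_{n+k}$, where a box in $P_{n+k}$ has $k$ strands on each side and $2n$ on top. The product joins the sides and applies Wick's formula on top. The trace is the normalised trace on $P_k$ and vanishes for $n>0$. The inclusion into $M_{k+1}$ adds a strand along the bottom.

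\begin{theorem}[\cite{GJS1,JSW,KS2}]\label{gjs}
For a subfactor planar algebra $P$ of modulus $\delta>1$, the $M_k$ are $II_1$ factors. They form the Jones tower of $M_0\subseteq M_1$, and this subfactor has planar algebra $P$.\qed
\end{theorem}

Descriptions of this tower by operator-valued semicircular systems appear in \cite{GJS2,HP}. The version we need is the following.

\begin{proposition}\label{ident}
In setting (I) or (II), let $E_k$ be the opposite of the algebra of those $N$-$B$-endomorphisms of $L^2(N)\otimes_BzX^k$ that preserve the parity of the degree.
\begin{itemize}
\item[(1)] $(E_k)_{k\ge0}$ is the GJS tower of $P^z$.
\item[(2)] In setting (II), $E_k=B_{-k}'\cap z_0Nz_0$ for $z=z_0$, and $E_k=B_{-1-k}'\cap z_1Nz_1$ for $z=z_1$.
\item[(3)] Each $[X^k]_N$ embeds in $\infty[L^2(B)]_N$ as an $N$-$N$-bimodule.
\end{itemize}
\end{proposition}

\begin{proof}
(1) An endomorphism is determined by its restriction to $zX^k$. The homogeneous components of this restriction are intertwiners $zX^k\to X^{2n}\otimes zX^k$, that is, boxes in $P^z_{n+k}$. Conversely, each such box extends to a bounded endomorphism. Composition is given by Wick's formula, and the trace of a finitely generated left $N$-module closes up the component of degree zero. So $\oplus_nP^z_{n+k}$, with the structure described above, is an $L^2$-dense $*$-subalgebra of $E_k$.

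(2) Parity is automatically preserved here. Up to tensoring on the right with invertible bimodules, compatibly with $k$, the bimodule $z_0X^k$ is ${}_{B_0}L^2(B_0)_{B_{-k}}$ and $z_1X^k$ is ${}_{B_{-1}}L^2(B_{-1})_{B_{-1-k}}$. The endomorphisms thus become right multiplications by the stated relative commutants.

(3) For $k\ge1$, inserting a cup on the left of $X^{k-1}$ defines an $N$-$B$-bimodule map $t:L^2(N)\otimes X^{k-1}\to L^2(N)\otimes zX^k$. Now $tt^*$ is a nonzero element of $E_k$, which is a factor by Theorem \ref{gjs}. So the ranges of the maps $yt$, $y\in E_k$, span a dense subspace. By induction, $L^2(N)\otimes X^k$ embeds in $\infty L^2(N)$ as an $N$-$B$-bimodule. Tensor this on the right with $L^2(N)$.
\end{proof}

\section{Flows and an isomorphism criterion}

Fix $(B,X)$ as in (I) or (II) and a minimal central projection $z$, and scale the trace so that $\tau(z)=1$. Let $A=E_0$, the even part of $B'\cap zNz$. This is a $II_1$ factor with dense $*$-subalgebra $A^\circ=\oplus_nP^z_n$.

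Put $\HH=[X]_N$ and $\K=[L^2(Bz)]_N$. Let $\Omega=1\otimes z\otimes1\in\K$, and write $u\otimes v$ for $u\Omega v$. Let $\nabla:N^\circ\to\HH$ be the derivation with $\nabla B=0$ and $\nabla s(\xi)=1\otimes\xi\otimes1$. By Wick's formula, $\nabla$ marks one strand of a tensor in all possible ways, and $\nabla^*$ forgets the mark. In particular $\nabla^*\nabla$ is multiplication by $n$ on $X^n$, and $\nabla^*$ has norm at most $\sqrt n$ in total degree $n$.

The algebra $\widetilde N=\Gamma(B,X\oplus L^2(Bz)^\sharp)$ is generated by $N$ and a circular element $c=zcz$ that commutes with $B$. Write $(u\otimes v)\#c=ucv$. The maps $\xi\mapsto\xi\#c$ and $\xi\mapsto(\xi\#c)^*$ from $\K$ to $L^2(\widetilde N)$ are isometric and have orthogonal ranges.

The next lemma is an amalgamated form of constructions in \cite{Vcl} and \cite[Appendix]{Shl2}.

\begin{lemma}\label{flow}
Let $L:\K\to\HH$ be a polynomial map, and put $\partial=L^*\nabla$ and $h=\nabla^*L\Omega$. The formulas
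$$
Du=\partial u\#c+(\partial(u^*)\#c)^*\quad(u\in N^\circ),\qquad Dc=-h
$$
define a $*$-derivation of $\widetilde N^\circ$. It generates a one-parameter group $(\beta_t)$ of automorphisms of $\widetilde N$ fixing $B$. For polynomials $u,v$, the automorphism $\beta=\beta_{\pi/2}$ satisfies
\begin{equation}\label{rot}
\|\beta(u)-u\|_2\le2\|Du\|_2,\qquad\|\beta(u)+v\|_2\le\|Du+v\|_2+\|Dv-u\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Define derivations $\partial_1,\partial_2:\widetilde N^\circ\to\widetilde N^\circ z\otimes_Bz\widetilde N^\circ$ as follows. The first extends $\partial$ and kills $c$ and $c^*$. The second kills $N^\circ$ and $c$, and sends $c^*$ to $\Omega$. The elements $\zeta_1=h^*$ and $\zeta_2=c$ commute with $B$, and
$$
\tau(\zeta_iu)=\langle\partial_iu,\Omega\rangle\qquad(u\in\widetilde N^\circ).
$$
For $i=2$ this is Wick's formula. For $i=1$, extend $\nabla$ to $\widetilde N^\circ$ by marking only $X$-strands, and extend $L$ as an $\widetilde N$-$\widetilde N$-bimodule map. Then $\langle\partial_1u,\Omega\rangle=\langle\nabla u,L\Omega\rangle=\langle u,h\rangle$.

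Put $\psi(u\otimes v\otimes w)=\tau(uE_B(v)w)$. The last display, applied to $vu$, gives
$$
\tau(u\zeta_iv)=\psi\big((\partial_i\otimes1+1\otimes\partial_i)(u\otimes v)\big).
$$
On a monomial, the maps $(\partial_2\otimes1+1\otimes\partial_2)\partial_1$ and $(\partial_1\otimes1+1\otimes\partial_1)\partial_2$ agree: each applies $\partial_1$ to one letter from $N^\circ$ and $\partial_2$ to one letter $c^*$, in all possible ways. Therefore the derivation $D'u=\partial_1u\#c-\partial_2u\#h^*$ satisfies $\tau\circ D'=0$. So does $Du=D'u+(D'(u^*))^*$, which is the derivation in the statement.

The algebra $\widetilde N^\circ$ is generated by $B$ and finitely many elements. Hence there is a constant $K$ with the following property. On a monomial of degree $n$ in these generators, $D$ produces at most $Kn$ monomials, raises the degree by at most $K$, and multiplies the product of the norms of the letters by at most $K$. It follows that $\beta_t(u)=\sum_kt^kD^ku/k!$ converges in norm for $t$ in an interval around $0$ that is independent of $u$. Each $\beta_t$ is a trace preserving $*$-homomorphism, so it extends normally to $\widetilde N$. We have $\beta_s\beta_t=\beta_{s+t}$ for small $s,t$. Thus the $\beta_t$ are automorphisms and extend to a one-parameter group, with $\frac d{dt}\beta_t(u)=\beta_t(Du)$.

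To get \eqref{rot}, integrate the derivatives of $\beta_t(u)$ and of $\beta_t(u\sin t-v\cos t)$ over $[0,\pi/2]$.
\end{proof}

The following criterion is part of \cite[Proposition 1.1]{Shl3}. Distances are measured in $\|\cdot\|_2$.

\begin{lemma}\label{aap}
Let $B\subseteq N\subseteq M$. Suppose that for every finite $F\subseteq N$, every $u\in M$ and every $\epsilon>0$, some automorphism $\beta$ of $M$ fixes $B$, moves each element of $F$ by less than $\epsilon$, and satisfies $\dist(\beta(u),N)<\epsilon$. Then $N\cong_BM$.
\end{lemma}

\begin{proof}
Let $(a_n)$ be dense in $N$, and let $(u_n)$ list a dense subset of $M$ with each term repeated infinitely often. Choose $\beta_n$ and $b_n\in N$ inductively so that $\beta_n$ moves the $a_j$ and $b_j$, $j<n$, by less than $2^{-n}$, and $\|\beta_n\cdots\beta_1(u_n)-b_n\|_2<2^{-n}$. The maps $\beta_1^{-1}\cdots\beta_n^{-1}|_N$ converge pointwise to a trace preserving embedding $\theta$ fixing $B$. Since $\|\theta(b_n)-u_n\|_2<2^{1-n}$, it is onto.
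\end{proof}

\section{Estimates for a random tensor}

Since $\delta>1$, we have $\dim P^z_2\ge2$. Fix orthonormal vectors $a_1,a_2\in P^z_2$, which we call \emph{blocks}. Each has four strands. For $w\in\{1,2\}^l$ put
$$
g=g_w=a_{w_1}\otimes\cdots\otimes a_{w_l}\in X^m,\qquad m=4l.
$$
Let $\E$ denote the average over $w$. For $i+j\le m$, let $g_{ij}:X^i\otimes X^j\to X^{m-i-j}$ be obtained from $g$ by bending its first $i$ strands down on the left and its last $j$ strands down on the right. Then $\|g_{ij}\|_2=1$. We shall use the Cauchy-Schwarz inequality for random intertwiners in the form
\begin{equation}\label{cs}
\|\E\,uv\|_2\le\|\E\,uu^*\|^{1/2}\,(\E\|v\|_2^2)^{1/2}.
\end{equation}

\begin{lemma}\label{mix}
Put $\gamma=2^{-1/8}$.
\begin{itemize}
\item[(1)] $\|\E\,g_{ij}g_{ij}^*\|^{1/2}\le2\gamma^{m-i-j}$ and $\|\E\,g_{ij}^*g_{ij}\|^{1/2}\le2\gamma^{i+j}$.
\item[(2)] For $s\ge1$, let $\Theta_s=\frac12\sum_{i=1}^2(a_i\otimes1_s)^*(1_s\otimes a_i)$, where $1_s$ is the identity of $X^s$. Then $\E(g\otimes1_s)^*(1_s\otimes g)=\Theta_s^l$, and $\Theta_s^l\to0$ as $l\to\infty$.
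\end{itemize}
\end{lemma}

\begin{proof}
(1) The unbent strands contain $k\ge(m-i-j-6)/4$ whole blocks. If $b$ is their tensor product, then $g_{ij}=(1\otimes b\otimes1)g'$, where $g'$ is independent of $b$ and $\|g'\|\le1$. So $\|\E\,g_{ij}g_{ij}^*\|\le\|\E\,bb^*\|=2^{-k}$. For the second bound, use in the same way the whole blocks among the bent strands. There are at least $(i+j-6)/4$ of them.

(2) The formula follows by removing one block at a time, using independence. The operator $\Theta_s$ is a contraction in a finite-dimensional $C^*$-algebra, so it suffices to exclude an eigenvalue $\lambda$ of modulus $1$.

Suppose that $\Theta_sv=\lambda v$ for an isometric intertwiner $v$ from a nonzero bimodule into $zX^sz$. Then $\lambda1$ is the average of the two contractions $(a_i\otimes v)^*(v\otimes a_i)$. This forces $v\otimes a_i=\lambda\,a_i\otimes v$ for $i=1,2$. The nonzero intertwiner $V=v^{\otimes4}$ has at least four output strands, and $V\otimes a_i=\lambda^4a_i\otimes V$. Apply the projection $a_1a_1^*$ to the first four strands. The equation for $i=1$ shows that this projection fixes $V$, and the equation for $i=2$ shows that it kills $V$. This is a contradiction.
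\end{proof}

By Wick's formula, $\E\,gg^*=\sum_{i=0}^m\rho_i$, where $\rho_i\in P^z_i$ is $\E\,g_{i0}^*g_{i0}$ with its strands bent. It does not depend on $m\ge i$, and $\|\rho_i\|_2\le2\gamma^i$ by \eqref{cs} and Lemma \ref{mix}. Similarly $\E\,g^*g=\sum_{j=0}^m\sigma_j$. So the limits
$$
\rho=\lim_{l\to\infty}\E\,gg^*,\qquad\sigma=\lim_{l\to\infty}\E\,g^*g
$$
exist in norm. They are positive elements of $A$ of trace $1$.

For $f\in A^\circ$, let $T_f:\K\to\HH$ be the polynomial map with $T_f\Omega=\nabla f$. For $x,y\in A$, let $x\boxtimes y$ be the operator $u\otimes v\mapsto ux\otimes yv$ on $\K$. Its adjoint is $x^*\boxtimes y^*$.

\begin{proposition}\label{est}
Let $C=8\sum_{n\ge1}n^4\gamma^n$. As $l\to\infty$:
\begin{itemize}
\item[(1)] $m^{-1}\E\,T_g^*T_g\to\rho\boxtimes\sigma$ in norm;
\item[(2)] $\limsup m^{-1}\|\E\,T_g(x\boxtimes y)T_g^*\|\le C\,|\tau(x\rho)\tau(y\sigma)|$ for all $x,y\in A^\circ$.
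\end{itemize}
\end{proposition}

\begin{proof}
In diagram notation, write $\nabla g=\sum_kg_{<k}\otimes g_{(k)}\otimes g_{>k}$, where $g_{(k)}$ is the marked strand.

(1) We have
$$
T_g^*T_g\Omega=\sum_{k,k'}g_{<k}\,g_{<k'}^*\otimes g_{>k'}^*\,g_{>k},
$$
with strand $k$ of $g$ joined to strand $k'$ of its mirror image. Wick's formula joins further strands on both sides of this pair. Each term is therefore a bent form of some $g_{i'j'}^*g_{ij}$ with $i+j=i'+j'<m$. This term occurs $m-i-j$ times, once for each position of the mark. If $\kappa_{iji'j'}$ is its average, then
$$
m^{-1}\E\,T_g^*T_g=\sum_{i+j=i'+j'<m}\frac{m-i-j}{m}\,\hat\kappa_{iji'j'}.
$$
By \eqref{haag}, \eqref{cs} and Lemma \ref{mix}(1), we have $\|\hat\kappa_{iji'j'}\|\le2(2i+2j+1)^2\gamma^{i+j}$. This bound is summable, so we may take limits term by term.

If $i=i'$, then independence gives $\kappa_{iji'j'}=\rho_i\otimes\sigma_j$ for large $m$. If $|i-i'|=s>0$, then, apart from boundedly many blocks at the two ends, $g$ is joined to its mirror image with a shift of $s$ strands. So $\kappa_{iji'j'}$ is obtained by inserting $\Theta_s^{l-O(1)}$, or its adjoint, in a fixed diagram. It tends to $0$ by Lemma \ref{mix}(2). This proves (1).

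(2) The operator $T_g(x\boxtimes y)T_g^*$ sends $1\otimes\xi\otimes1$ to
$$
\sum_{k,k'}g_{<k'}^*\,x\,g_{<k}\otimes g_{(k)}\otimes g_{>k}\,y\,g_{>k'}^*,
$$
with strand $k'$ of the mirror image joined to $\xi$. Split $x$ and $y$ into homogeneous components, of degree at most $d$ say, and expand both triple products by Wick's formula.

In each term, the first $i$ and last $j$ strands of $g$, and the first $i'$ and last $j'$ strands of its mirror image, are joined to one another or to $x$ and $y$. Here $|i-i'|\le d$ and $|j-j'|\le d$. The two marks lie among the remaining, free, strands. Up to bending, the term is
$$
(1\otimes g_{ij}\otimes1)\,\zeta\,g_{i'j'}^*,
$$
where $\zeta$ is made of components of $x$ and $y$ and of through strands. Thus $\zeta$ does not depend on $w$, and $\|\zeta\|\le\|x\|_2\|y\|_2$.

Let $S_{ij}$ be the sum of the averaged operators with given $(i,j)$, and put $n=m-i-j\ge1$. There are $O(n^2)$ of them, each with $O(n)$ free strands. By \eqref{haag}, \eqref{cs} and Lemma \ref{mix}(1),
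\begin{equation}\label{dom}
\|S_{ij}\|\le K_{x,y}\,n^4\gamma^n,
\end{equation}
where $K_{x,y}$ depends only on $x$ and $y$.

Now fix $n$ and let $\min(i,j)\to\infty$. Then $x$ and $y$ are each enclosed by a strand running from $g$ to its mirror image, so they have no free strands. If $|i-i'|=s>0$, average first over the blocks lying between $x$ and the free strands. This inserts a power of $\Theta_s$ or $\Theta_s^*$ whose exponent tends to infinity, while the bound on the rest of the diagram is unchanged. So the term tends to $0$. The same holds if $j\ne j'$.

In the terms with $i=i'$ and $j=j'$, the element $x$ and the blocks that meet it form a closed diagram, independent of the rest. Its average, summed over the components of $x$, is $\tau(x\rho)$. Likewise $y$ contributes $\tau(y\sigma)$. Therefore
$$
S_{ij}=\tau(x\rho)\tau(y\sigma)\,S^0_{ij}+o(1),
$$
where $S^0_{ij}$ is the corresponding operator for $x=y=z$. The latter is a sum of $n^2$ terms, each of norm at most $(2n)^2\cdot2\gamma^n$. For each $n$ there are at most $m$ pairs $(i,j)$, so (2) follows from \eqref{dom} by dominated convergence.
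\end{proof}

\section{Determination of $\Gamma(B,X)$}

Put $U(X)=(\infty\F(X))^\sharp$. When $X$ is a sum of irreducible bimodules of finite index, this real bimodule depends only on which irreducibles occur in tensor powers of $X$, that is, on the tensor category generated by $X$. Any real subbimodule $Y$ of $\infty\F(X)$ satisfies $Y\oplus U(X)\cong U(X)$, because $(\infty Y)^\sharp\cong\infty Y$.

\begin{theorem}\label{class}
Let $B$ be a $II_1$ factor and $X$ a real spherical bimodule with $1<\dim X\le\infty$, or let $(B,X)$ be as in (II). Then
$$
\Gamma(B,X)\cong_B\Gamma(B,U(X)).
$$
Consequently, two real spherical bimodules $X,Y$ of dimension greater than $1$ over a $II_1$ factor $B$ satisfy $\Gamma(B,X)\cong_B\Gamma(B,Y)$ if and only if they generate the same tensor category.
\end{theorem}

We first move a small corner of $c$ close to $N$, then all of $c$, and then apply Lemma \ref{aap}. We keep the notation of \S\S2--3. Choose $t_0>0$ such that each of $\rho$ and $\sigma$ is bounded away from zero on one of its spectral projections of trace at least $t_0$.

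In the next proposition the corner $pcq$ has $L^2$-norm $(\tau(p)\tau(q))^{1/2}$, while the error is of the order of the square of this number.

\begin{proposition}\label{corner}
Let $p,q\in A$ be nonzero projections of trace at most $t_0$. There are automorphisms $\beta_\nu$ of $\widetilde N$ fixing $B$ such that $\beta_\nu(u)\to u$ in $L^2$ for all $u\in N$ and for $u=c-pcq$, and
$$
\limsup_\nu\dist(\beta_\nu(pcq),N)\le4\sqrt C\,\tau(p)\tau(q).
$$
\end{proposition}

\begin{proof}
As $A$ is a factor, there are $x_0=px_0$ and $y_0=y_0q$ in $A$ with $x_0\rho x_0^*=p$ and $y_0^*\sigma y_0=q$. Fix $\eta>0$. By Kaplansky density, we can approximate $x_0,y_0,p,q$ in $L^2$ by $x,y,p',q'\in A^\circ$ without increasing operator norms. Put
$$
a=x\rho x^*,\qquad b=y^*\sigma y,\qquad t=\tau(a)\tau(b),\qquad c'=p'cq',\qquad f_w=xg_wy.
$$
If the approximations are good enough, then $t>0$, the numbers $|t-\tau(p)\tau(q)|$, $\|acb-c'\|_2$ and $\|c'-pcq\|_2$ are less than $\eta$, and
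\begin{equation}\label{supp}
\E\|f_w-p'f_wq'\|_2^2<\eta^2\quad\text{for all }l.
\end{equation}
For \eqref{supp}, write the difference as $(x-p'x)gy+p'xg(y-yq')$, and use that $\E\,gg^*$ and $\E\,g^*g$ are bounded uniformly in $l$.

Now keep $x,y,p',q'$ fixed and let $l\to\infty$. Put $L_w=m^{-1}T_{g_w}(x\boxtimes y)$. Since $(x\boxtimes y)(x\boxtimes y)^*=x^*x\boxtimes yy^*$, Proposition \ref{est} gives
\begin{equation}\label{LL}
m\,\E\,L_w^*L_w\to a\boxtimes b,\qquad\limsup m\,\|\E\,L_wL_w^*\|\le Ct.
\end{equation}
By the Leibniz rule, $\nabla f_w=mL_w\Omega+r_w$, where $r_w=T_x(z\otimes g_wy)+T_y(xg_w\otimes z)$ is bounded uniformly in $w$ and $l$. In particular,
\begin{equation}\label{grad}
\E\|\nabla(f_w^*)\|^2=\E\|\nabla f_w\|^2=m(t+o(1)).
\end{equation}

Take independent standard complex Gaussians $\epsilon_w$, with expectation $\mathbf E$, and set
$$
f=2^{-l/2}\sum_w\epsilon_wf_w,\qquad L=2^{-l/2}\sum_w\epsilon_wL_w.
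$$
Let $\partial$, $h$ and $D$ be attached to $L$ by Lemma \ref{flow}. We make three estimates.

First, for fixed $u\in N^\circ$, \eqref{LL} gives $\mathbf E\|\partial u\|^2=\E\|L_w^*\nabla u\|^2=O(1/m)$. Hence $\mathbf E\|Du\|_2^2\to0$.

Second, $\nabla^*L_w\Omega=m^{-1}\nabla^*\nabla f_w-m^{-1}\nabla^*r_w$, and all degrees occurring in $f_w$ and $r_w$ are $m+O(1)$. So $\mathbf E\|h-f\|_2^2=O(1/m)$. Together with the first estimate, this shows that $Dc+f$ and $Dc'+p'fq'$ tend to $0$ in mean square.

Third, we have
$$
\partial f=2^{-l}\sum_{w,w'}\bar\epsilon_{w'}\epsilon_w\,L_{w'}^*\nabla f_w.
$$
Its mean is $m\,\E\,L_w^*L_w\Omega+\E\,L_w^*r_w$. By \eqref{LL} and Cauchy-Schwarz, this tends to $a\otimes b$. The variables $\bar\epsilon_{w'}\epsilon_w-\delta_{ww'}$ are orthonormal, so by \eqref{LL} and \eqref{grad} the variance of $\partial f$ is
$$
2^{-2l}\sum_{w,w'}\|L_{w'}^*\nabla f_w\|^2\le\|\E\,L_wL_w^*\|\cdot\E\|\nabla f_w\|^2\le Ct^2+o(1).
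$$
Similarly, $\partial(f^*)=2^{-l}\sum\bar\epsilon_{w'}\bar\epsilon_wL_{w'}^*\nabla(f_w^*)$ has second moment at most $2Ct^2+o(1)$. Hence
$$
\limsup\mathbf E\|Df-acb\|_2^2\le3Ct^2.
$$

Let $F\subseteq N^\circ$ be finite. By these estimates, \eqref{supp} and Markov's inequality, for large $l$ there are values of the $\epsilon_w$ for which all of the following hold:
\begin{gather*}
\|Df-acb\|_2\le4\sqrt C\,t,\qquad\|f-p'fq'\|_2\le2\eta,\\
\|Dc+f\|_2\le\eta,\qquad\|Dc'+p'fq'\|_2\le\eta,\qquad\|Du\|_2\le\eta\quad(u\in F).
\end{gather*}
Then $\|Dc'+f\|_2\le3\eta$, $\|D(c-c')\|_2\le4\eta$ and $\|Df-c'\|_2\le4\sqrt C\,t+\eta$. By \eqref{rot}, $\beta=\beta_{\pi/2}$ moves the elements of $F\cup\{c-c'\}$ by at most $8\eta$, and
$$
\|\beta(c')+f\|_2\le4\sqrt C\,t+4\eta.
$$
Since $f\in N$, the proposition follows on letting $\eta\to0$ and letting $F$ increase to a dense subset of $N$.
\end{proof}

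\begin{proposition}\label{absorb}
In setting (I) or (II), $\Gamma(B,X)\cong_B\Gamma(B,X\oplus(\infty L^2(B))^\sharp)$.
\end{proposition}

\begin{proof}
We first claim that, for finite $F\subseteq N$ and $\epsilon>0$, some automorphism $\beta$ of $\widetilde N$ fixes $B$, moves $F$ by less than $\epsilon$, and has $\dist(\beta(c),N)<\epsilon$.

Choose $n$ with $1/n\le t_0$ and $5\sqrt C/n<\epsilon$. Write $z=p_1+\cdots+p_n$ with projections $p_i\in A$ of trace $1/n$, and list the corners $p_icp_j$ as $c_1,\dots,c_{n^2}$. The automorphisms that Proposition \ref{corner} provides for $c_k$ asymptotically fix every other corner, since these are corners of $c-c_k$.

Given $\eta>0$, we can therefore choose automorphisms $\beta_k$ and elements $f_k\in N$ successively, so that $\|\beta_k(c_k)-f_k\|_2\le5\sqrt C/n^2$, and so that $\beta_k$ moves each of the following by less than $\eta$: the elements of $F$, the $p_i$, the $c_{k'}$ with $k'>k$, and the $f_{k'}$ with $k'<k$. The composite $\beta=\beta_{n^2}\cdots\beta_1$ moves $F$ and the $p_i$ by at most $n^2\eta$, and
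$$
\|\beta(c_k)-f_k\|_2\le5\sqrt C/n^2+n^2\eta.
$$
Moreover $p_i\beta(c)p_j=\beta(p_icp_j)+O(n^2\eta)$ in $L^2$. Since $E_N$ commutes with multiplication by the $p_i$,
$$
\dist(\beta(c),N)^2=\sum_{i,j}\dist(p_i\beta(c)p_j,N)^2\le n^2\big(5\sqrt C/n^2+O(n^2\eta)\big)^2.
$$
Taking $\eta$ small proves the claim.

Now $M=\Gamma(B,X\oplus(\infty L^2(B))^\sharp)$ is generated by $N$ and circular elements $c^{(1)},c^{(2)},\dots$, which are free over $B$. Each is supported on a minimal central projection of $B$. An automorphism of $W^*(N,c^{(i)})$ that fixes $B$ extends to $M$, fixing the other $c^{(j)}$. Apply the claim to $c^{(1)},\dots,c^{(k)}$ in turn, each time adding to $F$ the approximants already found. This gives an automorphism $\beta$ that almost fixes $F$ and has every $\beta(c^{(i)})$, $i\le k$, as close to $E_N\beta(c^{(i)})$ as we wish.

These elements have bounded operator norms. So $\beta$ can be chosen to carry any given $*$-polynomial in $N$ and the $c^{(i)}$ close to $N$. Such polynomials are dense in $M$, and Lemma \ref{aap} applies.
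\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Let $N=\Gamma(B,X)$. If $\dim X=\infty$, then $X$ is the closure of an increasing union of real subbimodules $X_i$ as in (I). Proposition \ref{absorb} passes from $X_1$ to $X$ by (S1). Proposition \ref{ident}(3) passes from the $X_i$ to $X$ by inducing from $\Gamma(B,X_i)$ to $N$. So both are available in all cases.

By Proposition \ref{ident}(3), each of $\infty[L^2(B)]_N$ and $\infty[\F(X)]_N$ embeds in the other. Hence they are isomorphic. Proposition \ref{absorb} and (S1) now give
\begin{align*}
N&\cong_B\Gamma\big(N,(\infty[L^2(B)]_N)^\sharp\big)\cong_N\Gamma\big(N,(\infty[\F(X)]_N)^\sharp\big)\\
&=\Gamma(B,X\oplus U(X))\cong_B\Gamma(B,U(X)).
\end{align*}
This proves the first assertion and the `if' part of the second. For `only if', an isomorphism over $B$ identifies the bimodules $\F(X)$ and $\F(Y)$.
\end{proof}

\section{Determination of the tower}

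Let $P$ be a subfactor planar algebra of modulus $\delta>1$. Realise it as $P^{z_0}$ in setting (II). The $B_0$-bimodule $W=L^2(B_0)\otimes_{B_{-1}}L^2(B_0)$ is real and spherical. By a \emph{generator} we mean a real spherical $B_0$-bimodule that generates the same tensor category as $W$.

\begin{theorem}\label{tower}
Let $(M_k)_{k\ge0}$ be the GJS tower of $P$.
\begin{itemize}
\item[(1)] For every generator $Y$ with $1<\dim Y\le\infty$, the tower $(M_k)$ is isomorphic to $(B_{-k}'\cap\Gamma(B_0,Y))$.
\item[(2)] For every nonzero projection $p\in M_0$, the tower $(pM_kp)$ is isomorphic to $(M_k)$. In particular, the relative fundamental group of $M_0\subseteq M_1$ is $\mathbb R_{>0}$.
\item[(3)] The tower $(M_{k+1})_{k\ge0}$ is isomorphic to the GJS tower of the dual of $P$. For $j\ge1$, the tower $(M_{jk})_{k\ge0}$ is isomorphic to the GJS tower of the $j$-fold cabling of $P$.
\end{itemize}
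\end{theorem}

Taking $Y=dW$ in (1) gives the relative commutants in $B_0*_{B_{-1}}(B_{-1}\otimes LF(d))$, for any $1\le d\le\infty$. These are amalgamated free products of the kind introduced by Popa \cite{Ppa} and studied in \cite{PS}.

The proof uses two classical results. One is that $Q*LF(\infty)\cong LF(\infty)$ for every hyperfinite $Q$ \cite{Dyk}. The other is that every nonzero corner of $LF(\infty)$ is isomorphic to $LF(\infty)$ \cite{Rdl}.

\begin{proposition}\label{gjscorner}
In setting (II), $z_0\Gamma(B,X)z_0\cong_{B_0}\Gamma(B_0,\infty W)$.
\end{proposition}

\begin{proof}
View $W=z_0X^2z_0$ as a $B$-bimodule. Theorem \ref{class} and (S1) give
$$
\Gamma(B,X\oplus\infty W)\cong_B\Gamma(B,U(X)\oplus\infty W)\cong_B\Gamma(B,U(X))\cong_B\Gamma(B,X).
$$
So we may compute the corner of $\Gamma(B,X\oplus\infty W)$ instead.

Let $V$ be the real $\C^2$-bimodule of the graph with vertices $z_0$ and $z_1$, one edge joining them, and infinitely many loops at $z_0$. The bimodule $X\oplus\infty W$ is induced from the bimodule $L^2(B_{-1})\otimes V$ over $B_{-1}\otimes\C^2\subseteq B$. By (S1) and (S2),
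$$
\Gamma(B,X\oplus\infty W)=B*_{B_{-1}\otimes\C^2}\big(B_{-1}\otimes\Gamma(\C^2,V)\big).
$$
Suppose in general that a projection $z\in D$ is central in $N_1$ and that $N_1(1-z)=D(1-z)$. Then inspection of reduced words shows that
$$
z(N_1*_DN_2)z=zN_1*_{zD}zN_2z.
$$
We apply this twice. First, $z_0\Gamma(\C^2,V)z_0=Q*LF(\infty)$, where $Q$ is the abelian algebra generated by $z_0$ and $yy^*$, and $y=z_0yz_1$ is the circular element of the edge. Second, the corner we want is
$$
B_0*_{B_{-1}}\big(B_{-1}\otimes(Q*LF(\infty))\big).
$$
Since $Q*LF(\infty)\cong LF(\infty)$, this is $\Gamma(B_0,\infty W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
(1) By Proposition \ref{ident}, $M_k=B_{-k}'\cap z_0\Gamma(B,X)z_0$. By Proposition \ref{gjscorner} and Theorem \ref{class}, $z_0\Gamma(B,X)z_0\cong_{B_0}\Gamma(B_0,Y)$.

(2) Put $Q=LF(\infty)$ and $Z=\infty\F(W)$, and use the generator $Y=\infty L^2(B_0)\oplus Z^\sharp$. By (S1) and (S2),
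$$
\Gamma(B_0,Y)=\Gamma\big(B_0\otimes Q,\ (Z\otimes L^2(Q)\otimes L^2(Q))^\sharp\big).
$$
The factor $M_0$ contains $Q$, so after a unitary conjugation we may assume that $p\in Q$. By (S3),
$$
p\Gamma(B_0,Y)p=\Gamma\big(B_0\otimes pQp,\ (Z\otimes pL^2(Q)\otimes L^2(Q)p)^\sharp\big).
$$
Because $Z$ has infinite multiplicity, we may replace $pL^2(Q)\otimes L^2(Q)p$ here by $L^2(pQp)\otimes L^2(pQp)$. As $pQp\cong Q$, we get $p\Gamma(B_0,Y)p\cong_{B_0}\Gamma(B_0,Y)$. Now take relative commutants.

(3) Let $N=\Gamma(B,X)$. By Proposition \ref{ident}, the algebras $\check M_k=B_{-1-k}'\cap z_1Nz_1$ form the GJS tower of the dual of $P$. The vector $1\in L^2(B_0)\subseteq X$ gives a nonzero element of $z_0Nz_1$ that intertwines the two copies of $B_{-1}$. So does the partial isometry $v$ in its polar decomposition. Thus $p=vv^*$ lies in $M_1$ and $q=v^*v$ lies in $\check M_0$, and conjugation by $v$ carries $q\check M_kq$ onto $pM_{k+1}p$ for all $k$. Hence $(M_{k+1})$ is an amplification of $(\check M_k)$. By (2), applied to the dual of $P$, it is isomorphic to $(\check M_k)$.

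The $j$-fold cabling of $P$ is realised by $B_{-j}\subseteq B_0$, with tunnel $(B_{-jk})_k$. Its bimodule $L^2(B_0)\otimes_{B_{-j}}L^2(B_0)\cong W^j$ contains $W$, so it generates the same category as $W$. Apply (1) to both planar algebras with $Y=W$.
\end{proof}

\section{Conclusion}

Let $H$ be a Kac algebra of finite dimension $n>1$. A \emph{real representation} of $H$ is a $*$-representation $\pi$ on $\C^d$ whose matrix entries $v_{ij}\in H^*$ are self-adjoint. For $d=\infty$ we take direct sums of finite-dimensional ones. Its \emph{free Bogoliubov action} on $LF(d)=W^*(s_1,s_2,\dots)$, where the $s_j$ are free semicircular elements, is determined by
$$
a\cdot s_j=\sum_iv_{ij}(a)s_i\qquad(a\in H).
$$
The action is \emph{faithful} if every irreducible representation of $H$ occurs in a tensor power of $\pi$.

\begin{theorem}\label{main}
All faithful free Bogoliubov actions of $H$ on the factors $LF(d)$, $2\le d\le\infty$, are conjugate to one another. For each of them, $LF(d)^H\subseteq LF(d)$ is isomorphic to the GJS subfactor $M_0\subseteq M_1$ of $P(H)$.
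\end{theorem}

\begin{proof}
Choose an outer coaction $\lambda:B_0\to H\otimes B_0$ on the hyperfinite $II_1$ factor, written $\lambda(b)=\sum b_{(-1)}\otimes b_{(0)}$. Let $B_{-1}$ be its fixed point algebra. Then $B_{-1}\subseteq B_0$ is irreducible of index $n$, and $b\otimes b'\mapsto\lambda(b)(1\otimes b')$ extends to a unitary from $W$ onto $L^2(H)\otimes L^2(B_0)$. In particular, the slices $(\mathrm{id}\otimes\omega)\lambda(b)$ span $H$.

For a representation $\pi$, let $Y_\pi=\C^d\otimes L^2(B_0)$, with the usual right action and with left action $(\pi\otimes\mathrm{id})\lambda$. The assignment $\pi\mapsto Y_\pi$ respects direct sums and tensor products, and it takes the regular representation to $W$.

Now let $\pi$ be real and faithful, and let $e_j\in Y_\pi$ be the $j$-th basis vector tensored with $1$. Define $J(e_jb)=b^*e_j$. Invariance of the trace makes $J$ isometric. The relation $\sum_iv_{ji}v_{ki}=\delta_{jk}1$ gives $J(be_j)=e_jb^*$. So $J$ is a real structure, and $Y_\pi$ is a generator of dimension $d$.

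We have $\F(Y_\pi)=\F(\C^d)\otimes L^2(B_0)$, and the $s_j=s(e_j)$ are the standard free semicircular operators on the first tensor factor. Since $B_{-1}'\cap B_0=\C$, the $B_{-1}$-central vectors form the subspace $\F(\C^d)\otimes1$. Hence
$$
B_{-1}'\cap\Gamma(B_0,Y_\pi)=W^*(s_1,s_2,\dots)=LF(d).
$$
The definition of the left action on $Y_\pi$ gives
\begin{equation}\label{comm}
bu=\sum(b_{(-1)}\cdot u)\,b_{(0)}\qquad(b\in B_0,\ u\in LF(d)).
\end{equation}
Multiplication is injective on the algebraic tensor product $LF(d)\otimes B_0$, and the slices of $\lambda$ span $H$. So \eqref{comm} determines the action of $H$ from the inclusion $B_0\subseteq\Gamma(B_0,Y_\pi)$. It also shows that $B_0'\cap\Gamma(B_0,Y_\pi)=LF(d)^H$.

If $\pi'$ is another faithful real representation, and both have dimension at least $2$, then Theorem \ref{class} gives $\Gamma(B_0,Y_\pi)\cong_{B_0}\Gamma(B_0,Y_{\pi'})$. By \eqref{comm}, the restriction of this isomorphism to the relative commutants of $B_{-1}$ conjugates the two actions.

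Finally, by Theorem \ref{tower}(1), $LF(d)^H\subseteq LF(d)$ is isomorphic to the GJS subfactor of $P^{z_0}$. By Theorem \ref{gjs} its planar algebra is $P^{z_0}$, so it is irreducible of index $n$. The action is therefore outer. The fixed point subfactor of an outer action of $H$ has planar algebra $P(H)$ \cite{KLS}, so $P^{z_0}\cong P(H)$.
\end{proof}

\begin{remark}
The condition $d\ge2$ is necessary, since $LF(1)$ is abelian. As an example, the action of $S_3$ on $LF(2)$ given by its two-dimensional irreducible representation is conjugate to the action that permutes the six factors of $*_{g\in S_3}LF(\infty)$. Taking $X=dL^2(B)$ in Theorem \ref{class} and passing to relative commutants of $B$ recovers the isomorphism $LF(d)\cong LF(\infty)$ of \cite{OAI}.
\end{remark}

\begin{remark}
One would like to say that an inclusion of two copies of $LF(\infty)$ is always the GJS subfactor of its planar algebra. In infinite depth this is false. Let $\theta_1$ be the free shift of $*_{\mathbb Z}L\mathbb Z=LF(\infty)$, and let $\theta_2=\theta_1*\mathrm{id}$ on $LF(\infty)*LF(\infty)$. Both generate a copy of $\mathbb Z$ modulo inner automorphisms, so the diagonal subfactors $\{\mathrm{diag}(u,\theta_i(u))\}\subseteq M_2(LF(\infty))$ have the same planar algebra \cite{BDG}.

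An isomorphism of these subfactors would make $\theta_1$ outer conjugate to $\theta_2^{\pm1}$, and so would identify their crossed products. The first crossed product is $LF(2)$, which is solid \cite{Ozw}. The second contains $L\mathbb Z\otimes LF(\infty)$, so it is not solid.
\end{remark}

In finite depth we know of no counterexample. Theorems \ref{tower} and \ref{main} prove uniqueness for the subfactors that come from semicircular systems. Our flows need such a system to start from, and we have not been able to remove this hypothesis.

\begin{conjecture}
A finite depth inclusion of two copies of $LF(\infty)$, of finite index greater than $1$, is isomorphic to the GJS subfactor of its planar algebra.
\end{conjecture}

\end{document}
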